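\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\fe}{\mathfrak{e}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Two Periodic Orbits or KAM Tori:\\ the Spatial Anisotropic Kepler Problem and Flows near Ellipsoids}
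\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reduced spatial anisotropic Kepler problem is known to have infinitely many periodic orbits on each compact regular energy surface. We show that, near an ellipsoid, the existence of a third periodic orbit already forces invariant tori, unless the flow is periodic. More precisely, there is an integer $N$ such that every smooth energy surface in $\rr^4$ which is $C^N$-close to an ellipsoid has exactly two periodic orbits, or consists of periodic orbits, or contains a set of positive measure of KAM tori. No twist, non-resonance or Diophantine condition is assumed. The theorem applies to all small axially symmetric perturbations of the Kepler problem, and to all energy surfaces near a non-degenerate minimum. It also shows that every Riemannian metric on the two-sphere close to the round one is Zoll or has KAM tori. In particular, the round metric is not a $C^\infty$-limit of metrics with ergodic geodesic flow.
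\end{abstract}

\bigskip

\noindent{\bf AMS Subject Classification:} 37J40, 37J46, 70H08, 53D25, 70F05

\bigskip

\noindent{\bf Key Words: Kepler problem, invariant tori, Reeb flow, geodesic flow, ergodicity}

\tableofcontents

\section{Introduction and main results}

Gutzwiller \cite{G73,G90} proposed the anisotropic Kepler problem as a classical model for an electron bound to an impurity in a semiconductor, and it has become a basic example of chaotic Hamiltonian motion. In space, the Hamiltonian is
\[
\frac12(p_x^2+p_y^2+p_z^2)-\frac1{\sqrt{x^2+y^2+(1+\beta)z^2}},\qquad \beta>-1,
\]
and $\beta=0$ is the Kepler problem. If the angular momentum about the $z$-axis vanishes and the anisotropy is strong enough, passages near collision generate symbolic dynamics, see Devaney \cite{D78}. If the angular momentum is $\varpi>0$, there are no collisions, and reduction leads to
\begin{equation}\label{eq:red}
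H_\varpi(p_r,p_z,r,z)=\frac12(p_r^2+p_z^2)+\frac{\varpi^2}{2r^2}-\frac1{\sqrt{r^2+(1+\beta)z^2}}.
\end{equation}
For $-1<2h\varpi^2<0$, the energy surface $\M(h,\varpi,\beta)=H_\varpi^{-1}(h)$ is a three-sphere of contact type. It contains the planar Kepler orbit $\zeta_k$, which bounds a disk-like global surface of section. Up to scaling, the flow depends only on $\beta$ and on the eccentricity $\fe=\sqrt{1+2h\varpi^2}$ of $\zeta_k$.

Hu, Ou and Qiao \cite{HOQ26} proved that $\M(h,\varpi,\beta)$ carries infinitely many periodic orbits if $\beta\le0$, and Hu, Ou, Qiao and Yang \cite{HOQY26} settled the case $\beta>0$. Related results are in \cite{GLV13,HLOQS26,HQY25,SS26}. The method has two ingredients. A Reeb flow on $\mathbb S^3$ has two or infinitely many periodic orbits \cite{HWZ98,CHHL26}. If it has two, then by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL23} each of them is elliptic and satisfies
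\begin{equation}\label{eq:chhl}
\rho(\zeta)=A(\zeta)^2/\vol,
\end{equation}
where $\rho$ is the Seifert rotation number, $A$ is the action and $\vol$ is the contact volume.

The failure of \eqref{eq:chhl} is a twist condition of a global kind. It does not say where, or at which scale, the flow twists. So it leaves open the question behind Gutzwiller's model, namely whether the motion can be ergodic. The classical obstruction to ergodicity is KAM theory. It requires a non-degenerate twist \cite{M62}, or an arithmetic condition on the frequency, as in the theorems of R\"ussmann \cite{R02} and Herman \cite{FK09}. The Kepler problem has neither, because all its bounded orbits are periodic. Indeed, Katok \cite{K73} perturbed systems of this kind into ergodic ones with finitely many periodic orbits. In this paper we prove that, near the Kepler problem and near any ellipsoid, a flow without invariant tori is periodic or has only two periodic orbits.

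On $\cc^2$ we write $w_j=\sqrt{2I_j}\,e^{i\theta_j}$ and $\lambda_0=I_1d\theta_1+I_2d\theta_2$. Let $\cH$ be the space of smooth real functions on $\cc^2\setminus\{0\}$ with $H(tw)=t^2H(w)$ for $t>0$, and let $\|\cdot\|_s$ be the $C^s$-norm on $\{1/2\le|w|\le2\}$. Every smooth star-shaped hypersurface is $H^{-1}(1)$ for a unique positive $H\in\cH$, and the Hamiltonian flow $\varphi^t_H$ on it is the Reeb flow of $\lambda_0$. The ellipsoids correspond to
\[
H_a=a_1I_1+a_2I_2,\qquad a_1,a_2>0.
\]
A \emph{homogeneous symplectomorphism} is a diffeomorphism of $\cc^2\setminus\{0\}$ which preserves $\lambda_0$ and commutes with dilations. We say that a flow \emph{has KAM tori} if a set of positive Liouville measure is a union of smooth embedded invariant two-tori, on each of which the flow is smoothly conjugate to a Diophantine linear flow. Our main theorem is the following.

\begin{thm}\label{thm:main}
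There is an integer $N$ with the following property. For every $\Lambda\ge1$ there is $\varepsilon>0$ such that, if $a\in[\Lambda^{-1},\Lambda]^2$ and $H\in\cH$ satisfy $\|H-H_a\|_N<\varepsilon$, then exactly one of the following holds on $H^{-1}(1)$.
\begin{enumerate}
\item[(i)] The flow has KAM tori and infinitely many periodic orbits.
\item[(ii)] $\varphi_H^T=\id$ for some $T>0$.
\item[(iii)] The flow has exactly two periodic orbits.
\end{enumerate}
In cases (ii) and (iii), $H$ is a $C^\infty$-limit of functions $H_b\circ\Theta$ with $\Theta$ a homogeneous symplectomorphism, the topological entropy is zero, and $\varphi_H^{t_n}\to\id$ uniformly for some $t_n\to+\infty$.
\end{thm}

An invariant torus separates $\mathbb S^3$. Hence, in this neighbourhood of the ellipsoids, a flow with a dense orbit has exactly two periodic orbits. No flow is mixing, and no flow is both ergodic and of positive entropy. A single hyperbolic periodic orbit implies the existence of KAM tori.

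For the Kepler problem and its perturbations we obtain

\begin{thm}\label{thm:kepler}
On each of the energy surfaces in (a) and (b), either there are KAM tori and infinitely many periodic orbits, or all orbits are periodic, or there are exactly two periodic orbits.
\begin{enumerate}
\item[(a)] The component of $\{H_\varpi+W=h\}$ near $\M(h,\varpi,0)$, where $\beta=0$, $-1<2h\varpi^2<0$, and $W$ is any smooth function which is sufficiently $C^N$-small on a fixed neighbourhood of $\M(h,\varpi,0)$.
\item[(b)] Every energy surface sufficiently close to a non-degenerate local minimum of a smooth Hamiltonian on $\rr^4$.
\end{enumerate}
Moreover, there is a neighbourhood $\mathcal U$ of $\{\beta=0\}\cup\{\fe=0\}$ in $(-1,+\infty)\times[0,1)$ such that $\M(h,\varpi,\beta)$ has KAM tori for all $(\beta,\fe)\in\mathcal U$ with $\beta\ne0$ and $\fe>0$.
\end{thm}

No resonance is excluded in the last statement, and no normal form coefficient is computed. The only input is the information on $\zeta_k$ obtained in \cite{HOQ26,HOQY26}. Non-ergodicity at low energy has been studied for generic potentials in \cite{EGP25}, whereas (b) concerns every Hamiltonian and every low energy.

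The same question has a long history for geodesic flows. Donnay \cite{Do88} and Burns and Gerber \cite{BG89} constructed ergodic geodesic flows on $\mathbb S^2$, using regions of negative curvature. Knieper and Weiss \cite{KW02} asked whether a metric of positive curvature can have an ergodic geodesic flow, or one of positive Liouville entropy. Very recently, positive Liouville entropy was obtained arbitrarily $C^\infty$-close to the round metric \cite{PLE26}. We show that ergodicity cannot be obtained there.

\begin{thm}\label{thm:sphere}
Let $g$ be a smooth Riemannian metric on $\mathbb S^2$ which is sufficiently $C^N$-close to the round metric. Then $g$ is a Zoll metric, or its geodesic flow has KAM tori. In particular, the geodesic flow has no dense orbit in the unit tangent bundle and is not ergodic.
\end{thm}

Berger and Turaev \cite{BT19} found area-preserving maps of the disk which are $C^\infty$-close to the identity and have positive metric entropy. By the next result, Katok's Bernoulli maps \cite{K79} cannot be close to the identity.

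\begin{cor}\label{cor:disk}
Let $f\ne\id$ be a smooth area-preserving diffeomorphism of $\rr^2$ which is the identity outside the unit disk and is sufficiently $C^{N+2}$-close to the identity. Then a set of positive area is filled with smooth circles, on each of which an iterate of $f$ is conjugate to an irrational rotation.
\end{cor}

\begin{rem}
Avila and Krikorian have announced that a smooth pseudo-rotation of the disk close to a rigid rotation is a limit of conjugates of rotations, see \cite{FK18}. The approximation statement in case (iii) is the analogue for flows. Here we do not assume that the flow is a pseudo-rotation, but deduce this from the absence of tori. Our iteration is an almost reducibility scheme in the spirit of that work and of Eliasson \cite{E92}, and we use Lochak's averaging along periodic approximations \cite{Lo92}. The main new step is Lemma \ref{lem:morse}. It shows that an averaged Hamiltonian with no twist of polynomial size has only two critical points, with polynomial bounds.
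\end{rem}

\begin{rem}
The results are local, and we do not compute $N$. They do not decide the ergodicity of \eqref{eq:red} for parameters outside $\mathcal U$, nor the question of Knieper and Weiss for metrics far from the round one.
\end{rem}

The paper is organized as follows. In Section 2 we average the Hamiltonian along a nearby periodic flow and study the resulting system with one degree of freedom. Either it twists and produces KAM tori, or it can be linearized with polynomial loss. In Section 3 we iterate this alternative to prove Theorem \ref{thm:main}, and then derive the other results. The Appendix collects the calculus estimates and the twist theorem that we use.

\section{Analysis of the Averaged System}\label{sec:av}

In this section $\Lambda\ge1$ and positive integers $K\ge8$, $B$, $D$, $N$ are fixed. We consider a large integer $L$ and a Hamiltonian
\begin{equation}\label{eq:hyp}
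H=H_a+P\in\cH,\qquad a\in[\Lambda^{-1},\Lambda]^2,\qquad \|P\|_0\le L^{-8},\qquad \|P\|_N\le L^{N/2}.
\end{equation}
It is important to distinguish two kinds of constants. The letter $C$ denotes \emph{absolute} constants, which may change from line to line. The constants $C_s$, and those implicit in $O(\cdot)$, may depend on $s,\Lambda,K,B,D,N$, but not on $L$, $a$ or $P$. We always assume that $L$ is large in terms of $\Lambda,K,B,D,N$.

\begin{defi}
A function, map or tensor depending on the data \eqref{eq:hyp} is \textbf{moderate} if its $C^s$-norm is at most $C_sL^{C(s+1)}$ for all $s\ge0$, with one absolute constant $C$.
\end{defi}

The operations which preserve this class are listed in Appendix \ref{app:calc}. The integer $s_0$ below is the absolute constant of Theorem \ref{thm:kam}.

\subsection{Averaging along a periodic flow}

By Dirichlet's theorem there are coprime integers $k_1,k_2\ge1$ with $k_1\le L^4$ and $|k_1a_2/a_1-k_2|\le L^{-4}$. We put
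\[
k=(k_1,k_2),\qquad J=H_k=k_1I_1+k_2I_2,\qquad \nu=a_1/k_1 .
\]
The flow of $J$ is unitary and $2\pi$-periodic, and $|a-\nu k|\le\nu L^{-4}$. We write $\{F,G\}=dF(X_G)$.

\begin{lem}\label{lem:av}
If $N$ is large in terms of $D$, there are a homogeneous symplectomorphism $\Phi$ and $F,R\in\cH$ such that $\{F,J\}=0$,
\[
H\circ\Phi=\nu(J+F)+R,\qquad \|R\|_{s_0+1}\le L^{-D},
\]
and $\|F\|_s\le C_sL^{s-4}$, $\|\Phi^{\pm1}-\id\|_s\le C_sL^{s-3}$ for all $s\geq0$.
\end{lem}

\begin{proof}
In this proof $f=\cO(\delta)$ means $\|f\|_s\le C_s\delta L^s$ for all $s$. Thus $\{\cO(\delta),\cO(\delta')\}=\cO(L^2\delta\delta')$. Let $\tilde P=S_LP$ be the smoothing of $P$ from Appendix \ref{app:calc}. Then
\[
\tilde P=\cO(L^{-8}),\qquad \|P-\tilde P\|_{s_0+1}=O(L^{s_0+1-N/2}),\qquad \nu^{-1}(H_a+\tilde P)=J+\cO(L^{-4}).
\]
Consider a Hamiltonian $J+F+f$ with $\{F,J\}=0$, $F=\cO(L^{-4})$, $f=\cO(L^{-m})$ and $m\ge4$. Define
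\[
\bar f=\frac1{2\pi}\int_0^{2\pi}f\circ\varphi_J^t\,dt,\qquad
\chi=\frac1{2\pi}\int_0^{2\pi}t\,(f-\bar f)\circ\varphi_J^t\,dt .
\]
Both are $\cO(L^{-m})$, because $\varphi_J^t$ is unitary, and $\{J,\chi\}=\bar f-f$. For $|t|\le1$ we have $\varphi_\chi^t-\id=\cO(L^{-3})$. By the chain rule, composition with such a map preserves each class $\cO(\delta)$. Moreover,
\[
(J+F+f)\circ\varphi_\chi^1=J+(F+\bar f)+\int_0^1\{F+tf+(1-t)\bar f,\chi\}\circ\varphi_\chi^t\,dt,
\]
and the integral is $\cO(L^{-m-2})$. Starting from $F=0$ and $m=4$, we repeat this step until $m\ge D+s_0+2$, and let $\Phi$ be the composition of the maps obtained. The remainder $R$ is the sum of $\nu f$ and $(P-\tilde P)\circ\Phi$.
\end{proof}

We write
\begin{equation}\label{eq:g}
F=J\,(c_0+vg),\qquad c_0=\min F/J,\qquad v=\max F/J-c_0 .
\end{equation}
Then $|c_0|+v=O(L^{-4})$. \emph{In the rest of this section we assume $v\ge L^{-K-1}$.} The function $g$ is invariant under dilations and under $\varphi_J^t$, and its range is $[0,1]$. Interpolating between $\|g\|_0=1$ and $\|g\|_{s'}\le C_{s'}L^{K+1+s'}$ with $s'=(K+1)s$, we get
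\[
\|g\|_s\le C_sL^{s+1}.
\]
So $g$ is moderate. Note that the exponent does not depend on $K$.

\subsection{The reduced surface and the period function}

Let $M=J^{-1}(1)$, $\lambda=\lambda_0|_M$ and $\xi=\ker\lambda$. The Reeb vector field $X_J$ generates a circle action on $M$. The quotient $\cS$ is a sphere with cone points of orders $k_1$ and $k_2$, where order one means an ordinary point. The form $d\lambda$ induces an area form on $\cS$ of total area $2\pi/(k_1k_2)\le2\pi$. We give $M$ the invariant metric which is Euclidean on $\xi$ and for which $X_J$ is a unit normal to $\xi$.

A smooth function $u$ on $\cS$ is an invariant function on $M$. Let $X_u$ be the Hamiltonian vector field of its extension in $\cH$, restricted to $M$. It preserves $\lambda$, commutes with $X_J$ and satisfies $\lambda(X_u)=u$. It projects to the Hamiltonian vector field of $u$ on $\cS$, which we denote by the same symbol.

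For $j=1,2$, the slice $\{w\in M: w_j>0\}$ is a disk with Darboux coordinate $w_{3-j}$. Its projection to $\cS$ is the quotient by a group of rotations of order $k_j$. At each point of $\cS$ we use a slice with $k_jI_j\ge1/2$ there, and call it a \emph{Darboux chart}. It contains a ball of radius $L^{-C}$ about the lifted point, on which $g$, the metric and its inverse are moderate. Cone points of order at least two are critical points of $g$.

\begin{defi}
A connected component $\Gamma\subset\cS$ of a level set of $g$ is a \textbf{$\mu$-regular circle} if $|\nabla g|\ge\mu>0$ on $\Gamma$.
\end{defi}

Such a circle is a periodic orbit of $X_g$. The flow of $Y=\nabla g/|\nabla g|^2$ embeds it in a family $\Gamma_\ell\subset g^{-1}(\ell)$, and we denote by $T(\ell)$ the period of $\Gamma_\ell$. For any smooth function $\psi$, the divergence theorem gives
\begin{equation}\label{eq:div}
\frac d{d\ell}\int_{\Gamma_\ell}\psi\,dt=\int_{\Gamma_\ell}\operatorname{div}(\psi Y)\,dt .
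\end{equation}

\begin{lem}\label{lem:circle}
Let $0<\mu\le1$ and let $\Gamma_{\ell_0}$ be $\mu$-regular. Then $\Gamma_\ell$ is $\mu/2$-regular for $|\ell-\ell_0|\le(\mu/L)^C$. On this interval the following hold, with $L$ replaced by $L/\mu$ in the definition of moderate.
\begin{enumerate}
\item[(i)] The function $T$ is moderate and $T\ge L^{-C}$.
\item[(ii)] There is a primitive $u$ of $T/2\pi$, with $|u|\le2$, such that $X_J$ and $X_{u(g)}$ generate a free moderate action of $\TT^2$ on the preimage of $\bigcup\Gamma_\ell$ in $M$.
\item[(iii)] This preimage has moderate coordinates $(\theta_1,\theta_2,u)$, with moderate inverse, in which $\lambda=d\theta_1+u\,d\theta_2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from the bound on $D^2g$. By \eqref{eq:div}, $|T^{(s)}|\le C_s(L/\mu)^{Cs}\,T$. Since $\int T\,d\ell\le2\pi$, the case $s=1$ gives $T\le(L/\mu)^C$, so $T$ is moderate. In a Darboux chart, the velocity of a lifted orbit changes by less than half of its length during a time $L^{-C}$, so the lift does not close up in this time. A lift which stays in the chart closes up after at most $k_j$ periods. Hence $T\ge L^{-C}$.

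Let $u'=T/2\pi$, and write $u$ also for $u(g)$. On $\cS$ the flow of $X_u$ has minimal period $2\pi$. On $M$, its time-$2\pi$ map is therefore $x\mapsto\varphi_J^{\vartheta(x)}(x)$ for some circle-valued function $\vartheta$. This map pulls $\lambda$ back to $\lambda+d\vartheta$, so $\vartheta$ is constant. After adding a constant to $u$, the flow is $2\pi$-periodic on $M$, and we obtain a free action of $\TT^2$.

On $\cS$, the bracket $[X_u,Y]$ annihilates $g$, so $[X_u,Y]=bX_u$ with $|b|\le(L/\mu)^C$. Thus $D\varphi_u^t$ maps $X_u$ to $X_u$, and maps $Y$ to $Y$ plus a multiple of $X_u$ with coefficient at most $|t|\sup|b|$ in absolute value. So $\|D\varphi_u^t\|\le(L/\mu)^C$ for $|t|\le2\pi$. The same bound holds on $M$, because the flow preserves $X_J$ and $\xi\cong T\cS$. By Appendix \ref{app:calc}, the action is moderate.

Finally, let $\sigma(\ell)$ be a trajectory of $Y$ in $M$. It is tangent to $\xi$. The map $(\theta_1,\theta_2,\ell)\mapsto\varphi_J^{\theta_1}\varphi_u^{\theta_2}\sigma(\ell)$ pulls $\lambda$ back to $d\theta_1+u\,d\theta_2$. Since $u'\ge L^{-C}$, this proves (iii).
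\end{proof}

\subsection{Twist and invariant tori}

\begin{prop}\label{prop:twist}
Let $D$ be large in terms of $K$ and $B$. If some $L^{-B}$-regular circle satisfies $|T'|>L^{-B}$, then $H$ satisfies alternative (i) of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
In this proof $C'$ denotes exponents which depend on $K$ and $B$, but not on $D$. We use the coordinates of Lemma \ref{lem:circle}(iii) and put $y_1=J$, $y_2=Ju$. Then $\lambda_0=y_1d\theta_1+y_2d\theta_2$ and
\[
\nu(J+F)=y_1E(y_2/y_1),\qquad E=\nu(1+c_0+vg),\qquad \frac{d^2E}{du^2}=-4\pi^2\nu v\,\frac{T'}{T^3}.
\]
So $E$ and $|E''|$ are at least $L^{-C'}$ on the given circle. The gradient of $y_1E(y_2/y_1)$ is $(E-uE',E')$, and its direction turns with speed $EE''/((E-uE')^2+E'^2)$. Hence the curve $y_1E(y_2/y_1)=1$ has curvature at least $L^{-C'}$ at the corresponding point. After exchanging the two pairs of variables if necessary, it is a graph $y_1=-G_0(y_2)$ over an interval $|y_2-y^0|\le L^{-C'}$, where
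\[
|G_0''(y^0)|\ge L^{-C'},\qquad \|G_0\|_{C^{s_0+2}}\le L^{C'} .
\]
Over half of this interval, the surface $\{H\circ\Phi=1\}$ is a graph $y_1=-G_0(y_2)-G_1(\theta_1,\theta_2,y_2)$ with $\|G_1\|_{C^{s_0+1}}\le L^{C'-D}$. Its orbits, parametrized by $\theta_1$, solve Hamilton's equations for $G_0+G_1$. Let $f$ be the time-$2\pi$ map.

Fix an integer value of $C'$ for which these bounds hold, and put
\[
n=L^{4C'},\qquad \delta=\big(2\pi nG_0''(y^0)\big)^{-1},\qquad y_2=y^0+\delta\eta,\quad |\eta|\le1 .
\]
If $G_1=0$, then by Taylor's formula $f^n$ is $O(L^{-C'})$-close in $C^{s_0}$ to $(\theta_2,\eta)\mapsto(\theta_2+\omega+\eta,\eta)$, where $\omega=2\pi nG_0'(y^0)$. The flow of $G_0$ is a shear, so its derivatives up to order $s_0+1$ and time $2\pi n$ are bounded by a power of $L$ independent of $D$. In the frame moving with this flow, we see that $G_1$ changes $f^n$ by at most $L^{-1}$ in $C^{s_0}$, provided $D$ is large.

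Theorem \ref{thm:kam} now gives a family of $f^n$-invariant circles of positive total area, with Diophantine rotation numbers. Let $\gamma$ be one of them. Since $f$ is exact, $f(\gamma)$ meets $\gamma$. Both are minimal sets of $f^n$, so $f(\gamma)=\gamma$. On $\gamma$, the map $f$ commutes with a minimal rotation, so it is a rotation in the same coordinate, and it is Diophantine. The saturation of $\gamma$ is an embedded torus. On it the return time is cohomologous to a constant, so the flow is conjugate to a linear one. Between two circles with different rotation numbers, the Poincar\'e--Birkhoff theorem gives infinitely many periodic orbits.
\end{proof}

\subsection{The averaged system without twist}

We now assume the opposite:
\begin{equation}\label{eq:nt}
|T'|\le L^{-B}\quad\text{on every $L^{-B}$-regular circle,}
\end{equation}
where $B$ exceeds an absolute constant. This is a hypothesis on regular circles only. A priori $g$ may have many critical points, of any type, and we have to exclude them quantitatively.

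Put $T_1=14\max(k_1,k_2)$. Let $\cZ$ be the set of critical points of $g$ at which $|\det D^2g|\ge\frac12T_1^{-2}$ in a Darboux chart. By the Morse lemma in Appendix \ref{app:calc}, each $p\in\cZ$ has a moderate chart $(x,y)$ of radius $\varrho=L^{-C}$, with moderate inverse, in which
\[
g-g(p)=xy\quad\text{or}\quad g-g(p)=\pm(x^2+y^2).
\]
The area form is $m(x,y)\,dx\wedge dy$, with $m$ and $1/m$ moderate, and we may assume $m>0$. At a cone point the chart is equivariant. Each chart contains only one critical point. So, after decreasing $\varrho$, the charts are pairwise disjoint in $\cS$, and those at ordinary points are embedded. Comparing areas, we get $\#\cZ\le L^C$.

\begin{lem}\label{lem:near}
Suppose that $q\in\cS$ lies on a non-constant periodic orbit of $X_g$ of period at most $14$, and that $|\nabla g(q)|\le L^{-C}$, with $C$ large enough. Then $q$ lies in the Morse chart of a point of $\cZ$, at distance at most $L^C|\nabla g(q)|$ from its center, for another absolute constant $C$.
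\end{lem}

\begin{proof}
We work in a Darboux chart. By the inverse function theorem applied to $X_g$, it suffices to prove $|\det D^2g(q)|\ge T_1^{-2}$. Suppose that this fails. The matrix $Z=DX_g(q)$ has trace zero, so $Z^2=-(\det Z)I$, and $|\det Z|<T_1^{-2}$. Hence $\|e^{tZ}\|\le L^C$ for $|t|\le T_1$. Let $\delta=|X_g(q)|$. If $\delta\le L^{-C}$ with $C$ large, variation of constants shows that the lifted orbit stays in the chart for $0\le t\le T_1$, and that
\[
q(t)-q=t\,U_tX_g(q)+O(tL^C\delta^2),\qquad U_t=\int_0^1e^{\tau tZ}\,d\tau .
\]
The eigenvalues of $tZ$ are $\pm\sigma$ with $\sigma^2\in[-1,1]$. So $\det U_t=2(\cosh\sigma-1)/\sigma^2\ge1/2$, and $|U_tX_g(q)|\ge L^{-C}\delta$. It follows that $q(t)\ne q$ for $0<t\le T_1$. But the lift closes up after at most $\max(k_1,k_2)$ periods, a contradiction.
\end{proof}

\begin{lem}\label{lem:morse}
Assume \eqref{eq:nt}. Then $g$ has exactly two critical points on $\cS$, a minimum and a maximum, and both belong to $\cZ$. Outside their Morse charts of radius $\varrho/2$ we have $|\nabla g|\ge L^{-C}$. The period function is moderate on $[0,1]$, and there is $T_0\ge L^{-C}$ with
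\[
|T(\ell)-T_0|\le L^{C-B},\qquad 0\le\ell\le1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: a first regular circle.} For a regular value $\ell$, consider the sum of the periods of the components of $g^{-1}(\ell)$. Its integral over $[0,1]$ is at most the area of $\cS$. By Sard's theorem, the regular values for which this sum is at most $4\pi$ form a set of measure at least $1/2$. Since $\#\cZ\le L^C$, one of them, say $\ell_0$, is at distance at least $L^{-C}$ from $g(\cZ)$. Let $\Gamma_{\ell_0}$ be a component of this level, and let $T_0\le4\pi$ be its period. By Lemma \ref{lem:near}, $\Gamma_{\ell_0}$ is $L^{-C}$-regular.

\emph{Step 2: continuation.} Let $\mu=L^{-C_*}$, where the absolute constant $C_*$ is large compared with all the constants $C$ in Steps 1, 3 and 4. These constants do not depend on $C_*$. We take $B$ large compared with $C_*$. Let $[\ell_-,\ell_+]$ be the maximal interval around $\ell_0$ on which the circles $\Gamma_\ell$ are $\mu$-regular. By \eqref{eq:nt}, on this interval
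\[
|T-T_0|\le L^{-B},\qquad\text{so}\qquad T\le14 .
\]
Near each $\ell\in[\ell_-,\ell_+]$, on an interval whose length is a fixed power of $\mu/L$, we have $|T'|\le L^{-B}$, while $|T'''|$ is bounded by a fixed power of $L/\mu$, by Lemma \ref{lem:circle}. Since $B$ is large, Taylor's formula gives
\begin{equation}\label{eq:T2}
|T''|\le1\quad\text{on }[\ell_-,\ell_+].
\end{equation}
The circle $\Gamma=\Gamma_{\ell_+}$ contains a point at which $|\nabla g|=\mu$. By Lemma \ref{lem:near}, this point is within $L^C\mu$ of some $p_+\in\cZ$.

\emph{Step 3: $p_+$ is not a saddle.} Suppose that it is. A level curve which meets the Morse chart of an extremum is contained in that chart, so $\Gamma$ avoids all such charts. For each saddle $p\in\cZ$, choose a moderate cut-off function $\psi_p\ge0$ which is supported in the disk of radius $\varrho/2$ and equals $1$ on the disk of radius $\varrho/4$. Put $\psi_0=1-\sum\psi_p$. By Lemma \ref{lem:near}, $|\nabla g|\ge L^{-C}$ on $\Gamma\cap\operatorname{supp}\psi_0$. Applying \eqref{eq:div} twice, we get
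\[
\Big|\frac{d^2}{d\ell^2}\int_{\Gamma_\ell}\psi_0\,dt\Big|\le L^C\quad\text{at }\ell=\ell_+ .
\]
The rest of $T(\ell)$ is a sum over the passages of $\Gamma_\ell$ through the charts of the saddles. There are at most $2\,\#\cZ$ passages. After reflections of the coordinates, a passage is a branch $xy=\eta$ with $x,y>0$ and $\eta=|\ell-g(p)|>0$. It contributes
\[
\tau(\eta)=\int_0^\infty V(x,\eta/x)\,\frac{dx}x,\qquad V=\psi_p\,m,\qquad V(0,0)\ge L^{-C}.
\]
The substitution $y=\eta/x$ gives
\[
\eta\,\tau'(\eta)=\int_0^\infty V_y(\eta/y,y)\,dy=:\phi(\eta),\qquad
\phi'(\eta)=\int_\eta^1V_{xy}(\eta/y,y)\,\frac{dy}y .
\]
So $\phi(0^+)=-V(0,0)$ and $|\phi'(\eta)|\le L^C|\log\eta|$. Therefore
\[
\eta^2\tau''(\eta)=\eta\phi'-\phi=V(0,0)+O(L^C\eta|\log\eta|),
\qquad\text{and hence}\qquad \tau''(\eta)\ge L^{-C}\eta^{-2}-L^C .
\]
The singular terms of all the passages have the same sign, so they cannot cancel. For the passage near $p_+$ we have $\eta\le L^C\mu^2$. Summing, we obtain $T''(\ell_+)\ge L^{-C}\mu^{-4}-L^C>1$. This contradicts \eqref{eq:T2}.

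\emph{Step 4: the two ends.} Thus $p_+$ is an extremum, and $\Gamma$ is a circle of radius at most $L^C\mu$ in its Morse chart. If $p_+$ were a minimum, all the circles $\Gamma_\ell$ with $\ell_0\le\ell\le\ell_+$ would lie inside $\Gamma$. Then $|\nabla g|\le L^C\mu$ on $\Gamma_{\ell_0}$, contrary to Step 1. So $p_+$ is a local maximum. In the same way, $\Gamma_{\ell_-}$ is a small circle around a local minimum $p_-\in\cZ$. The union of the two small disks and of the annulus $\bigcup_{\ell_-\le\ell\le\ell_+}\Gamma_\ell$ is open and closed, so it is all of $\cS$. This proves the claims on the critical points and on $\nabla g$.

\emph{Step 5: the period.} If $p_\pm$ has order $k_\pm$ and $\eta=|\ell-g(p_\pm)|\le\varrho^2/4$, then
\[
T(\ell)=\frac1{2k_\pm}\int_0^{2\pi}m(\sqrt\eta\cos\vartheta,\sqrt\eta\sin\vartheta)\,d\vartheta .
\]
This is an even moderate function of $\sqrt\eta$, hence a moderate function of $\eta$. Together with Lemma \ref{lem:circle}, this shows that $T$ is moderate on $[0,1]$. The circles with $L^{-B}\le\ell\le1-L^{-B}$ are $L^{-B}$-regular, so $|T'|\le L^{-B}$ for them. On the two remaining intervals $|T'|\le L^C$. The estimate for $T-T_0$ follows.
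\end{proof}

The next proposition linearizes the resulting torus action. Without the bounds, this is a special case of the classification of contact toric manifolds \cite{Le03}.

\begin{prop}\label{prop:lin}
Assume \eqref{eq:nt}. There are a homogeneous symplectomorphism $\Psi$ preserving $J$, with $\Psi^{\pm1}$ moderate, and $b\in\rr^2$ such that
\[
\|\nu(J+F)\circ\Psi-H_b\|_0\le L^{C-B},\qquad |b-a|=O(L^{-4}).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a torus action.} Let $u$ be a primitive of $T/2\pi$ on $[0,1]$, regarded as a function of $g$. It is moderate by Lemma \ref{lem:morse}. As in Lemma \ref{lem:circle}(ii), we normalize it so that $|u|\le2$ and $X_J$, $X_u$ generate an action of $\TT^2$ on $M$. This action is free outside the two fibres over $p_\pm$, and each level set of $g$ in $M$ is one orbit.

The bound $\|D\varphi_u^t\|\le L^C$, $|t|\le2\pi$, holds outside the two Morse charts by the proof of Lemma \ref{lem:circle}. Inside them, in polar coordinates $(\varsigma,\vartheta)$, we have $X_u=f\partial_\vartheta$ with $f$ and $1/f$ moderate. Then $[X_u,\partial_\varsigma]=-(\partial_\varsigma f/f)X_u$, and the same argument applies to the frame $(X_u/\varsigma,\partial_\varsigma)$. So the action is moderate on all of $M$.

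\emph{Step 2: a basis of the lattice.} At a point of the fibre over $p_+$ or $p_-$, the isotropy group is one-dimensional. It acts faithfully on $\xi$, since it fixes $X_J$ and the torus action is effective. So it is a circle, acting on $\xi$ with weight $\pm1$. Let $u_1,u_2$ be integer combinations of $1$ and $u$ which generate these two circles. Since $u_j=\lambda(X_{u_j})$, each $u_j$ vanishes on its fibre. We choose the signs so that it is positive elsewhere.

The sphere $M$ is obtained from $\TT^2\times[0,1]$ by collapsing these circles at the two ends. As $M$ is simply connected, the circles form a basis of the lattice. Thus $1=k_1'u_1+k_2'u_2$ with positive integers $k_j'$. These integers are the orders of the isotropy groups of $\varphi_J$ on the two fibres, and $\varphi_J$ is free elsewhere. After relabelling, therefore,
\[
k_1u_1+k_2u_2=1 .
\]
The range of $u_j$ has length $1/k_j$ and that of $u$ has length $1/(k_1k_2)$. So the coefficients of $u_1,u_2$ are at most $L^C$, and the action is also moderate in this basis.

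\emph{Step 3: the conjugacy.} Average the metric of $M$ over $\TT^2$. The new metric and its inverse are moderate, and $\xi$ is still orthogonal to $X_J$. Let $\sigma(s)$, $0<s<1/k_1$, be a gradient line of $u_1$, parametrized by $u_1(\sigma(s))=s$. It is orthogonal to the orbits, hence tangent to $\xi$. For $w\in M$ with $w_1w_2\neq0$, define
\[
\Psi(w)=\varphi_{u_1}^{\arg w_1}\varphi_{u_2}^{\arg w_2}\,\sigma(I_1(w)).
\]
Then $u_j\circ\Psi=I_j$ and $\Psi^*\lambda=I_1d\theta_1+I_2d\theta_2=\lambda$. On any set $\{\min(I_1,I_2)\ge L^{-C}\}$ the map $\Psi$ is moderate, because there $\sigma$ is a trajectory of the moderate vector field $\nabla u_1/|\nabla u_1|^2$.

Now consider the end $u_1=0$. A geodesic which leaves this fibre orthogonally stays orthogonal to all orbits, since the generators are Killing fields. So it is a gradient line of $u_1$. All gradient lines are related by the action, so near this end $\sigma$ is such a geodesic, starting at a point $x_0$. Identify $\xi_{x_0}$ with $\cc$ in such a way that $\varphi_{u_1}^\theta$ acts as $e^{i\theta}$ and $\sigma$ starts along the positive real axis. On a disk of radius $L^{-C}$, the function $u_1\circ\exp_{x_0}$ is moderate and rotation invariant, and its Hessian at $0$ is at least $L^{-C}$. So it is a moderate function of the squared radius, with moderate inverse. Consequently, for $I_1\le L^{-C}$,
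\[
\Psi(w)=\varphi_{u_2}^{\arg w_2}\exp_{x_0}\big(\alpha(I_1)\,w_1\big)
\]
with a positive moderate function $\alpha$. The other end is treated in the same way.

Hence $\Psi$ extends to a moderate bijection of $M$ which preserves $\lambda$. It preserves the volume form $\lambda\wedge d\lambda$, so it is a diffeomorphism with moderate inverse. Its homogeneous extension preserves $\lambda_0$ and $J$.

\emph{Step 4: the estimate.} By Lemma \ref{lem:morse}, $g$ differs from $2\pi(u-\min u)/T_0$ by at most $L^{C-B}$. Moreover, $u\circ\Psi$ is a linear combination of $I_1$ and $I_2$ on $M$. Since $\nu J=O(1)$ on the shell, \eqref{eq:g} gives the first inequality for some $b$. On the two coordinate axes we find $b_j=\nu k_j(1+O(L^{-4}))$, which gives the second.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The inductive step}

The results of Section \ref{sec:av} combine into one alternative. The essential point is that the exponent $\kappa$ below does not depend on the accuracy $K$.

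\begin{prop}\label{prop:step}
There is an absolute integer $\kappa\ge1$ with the following property. For every $K\ge8$ there is an integer $N(K)\ge17$, and for every $\Lambda$ there are constants $L_*$ and $C_s$, such that the following holds. If $L\ge L_*$ and $H$ satisfies \eqref{eq:hyp} with $N=N(K)$, then either $H$ satisfies alternative (i) of Theorem \ref{thm:main}, or there are $b\in\rr^2$ and a homogeneous symplectomorphism $\Theta$ with
\[
\|H\circ\Theta-H_b\|_0\le L^{-K},\qquad |b-a|\le L^{-3},\qquad \|\Theta^{\pm1}\|_s\le C_sL^{\kappa s}\quad(s\ge1).
\]
\end{prop}

\begin{proof}
Let $B=K+C$, with $C$ a large absolute constant. Choose $D>K$ as in Proposition \ref{prop:twist}, and then $N$ as in Lemma \ref{lem:av}. If $v<L^{-K-1}$, take $\Theta=\Phi$ and $b=\nu(1+c_0)k$. Otherwise, if \eqref{eq:nt} fails, Proposition \ref{prop:twist} gives alternative (i). If \eqref{eq:nt} holds, take $\Theta=\Phi\circ\Psi$, with $\Psi$ and $b$ from Proposition \ref{prop:lin}.
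\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

Put $m=4\kappa+2$, $K=8m$ and $N=N(K)$. We use Proposition \ref{prop:step} with $2\Lambda$ in place of $\Lambda$. Let $L_0$ be a large integer, and put $L_{n+1}=L_n^m$ and $\varepsilon=L_0^{-8}$. The three alternatives exclude each other, and (i) is invariant under homogeneous symplectomorphisms. We assume that (i) fails.

\emph{Step 1: the iteration.} We construct $a^n\in[(2\Lambda)^{-1},2\Lambda]^2$ and homogeneous symplectomorphisms $\Theta_n$ such that
\begin{equation}\label{eq:ind}
H\circ\Theta_n=H_{a^n}+P_n,\qquad \|P_n\|_0\le L_n^{-8},\qquad \|\Theta_n^{\pm1}\|_s\le L_n^{s/4}\quad(1\le s\le N).
\end{equation}
Start with $a^0=a$ and $\Theta_0=\id$, and assume \eqref{eq:ind} for some $n$. Both $H$ and $H\circ\Theta_n$ are comparable to $|w|^2$. So $|\Theta_n(w)|/|w|$ is bounded above and below in terms of $\Lambda$. The chain rule gives $\|P_n\|_N=O(L_n^{N/4})\le L_n^{N/2}$.

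Proposition \ref{prop:step} therefore provides $b$ and $\Theta$. We put $a^{n+1}=b$ and $\Theta_{n+1}=\Theta_n\circ\Theta$. Then $\|P_{n+1}\|_0\le L_n^{-K}=L_{n+1}^{-8}$. The frequencies stay in the required range, because $\sum L_n^{-3}$ is small. Let
\[
Q_n(s)=\max_{1\le j\le s}L_n^{-j/4}\|\Theta_n^{\pm1}\|_j .
\]
Since $m/4=\kappa+1/2$, the chain rule gives
\[
Q_{n+1}(s)\le C_sL_n^{-1/4}\max\{1,Q_n(s)\}\qquad\text{for all }s\ge1,
\]
with $C_s$ independent of $n$. For $L_0$ large, the case $s=N$ completes the induction. For any fixed $s$, the same inequality shows that $Q_n(s)$ is bounded in $n$. Hence
\begin{equation}\label{eq:all}
\|\Theta_n^{\pm1}\|_s+\|P_n\|_s=O(L_n^{s/4})\qquad\text{for every }s\ge1,
\end{equation}
where the constants may now depend on $H$.

By interpolation, $\|P_n\|_1=O(L_n^{-7})$ and $\|P_n\|_2=O(L_n^{-6})$. The flow of $H_{a^n}$ is unitary. So, on the energy surface of $H\circ\Theta_n$,
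\begin{equation}\label{eq:close}
\big|\varphi^t_{H\circ\Theta_n}(w)-\varphi^t_{H_{a^n}}(w)\big|=O(|t|L_n^{-7})\qquad\text{for all }t\in\rr .
\end{equation}

\emph{Step 2: periodic orbits.} There are at least two periodic orbits \cite{CH16}. Suppose that there are three. Their images under $\Theta_n^{-1}$ are at mutual distances at least $cL_n^{-1/4}$, where $c>0$ does not depend on $n$.

Two of these images cannot both contain a point with $|w_2|\le L_n^{-1}$ when $n$ is large. Indeed, by \eqref{eq:close}, flowing one of the two points for a bounded time would bring it within $O(L_n^{-1})$ of the other. The same holds for $w_1$. So one of the three orbits, say of period $T$, has the following property for infinitely many $n$: its image contains a point with $|w_1|,|w_2|>L_n^{-1}$.

Applying \eqref{eq:close} at this point, we get $|e^{ia_j^nT}-1|=O(L_n^{-6})$ for $j=1,2$. Applying it again at an arbitrary point, we see that $\varphi^T_{H\circ\Theta_n}$ is $O(L_n^{-6})$-close to the identity. Hence $\varphi_H^T$ is $O(L_n^{-5})$-close to the identity for infinitely many $n$, and $\varphi_H^T=\id$. This proves that (ii) or (iii) holds.

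\emph{Step 3: entropy and recurrence.} The derivative of $\varphi^t_{H\circ\Theta_n}$ grows at an exponential rate $O(\|P_n\|_2)$, which tends to zero. All these flows are conjugate to $\varphi_H^t$, so the topological entropy is zero.

By Dirichlet's theorem there is $t_n\in(2\pi/a_1^n)\mathbb N$, with $0<t_n=O(L_n^3)$, such that $\varphi_{H_{a^n}}^{t_n}$ is $O(L_n^{-3})$-close to the identity. By \eqref{eq:ind} and \eqref{eq:close}, $\varphi_H^{t_n}\to\id$ uniformly. The $t_n$ are bounded away from zero. So either $t_n\to+\infty$, or the flow is periodic, in which case we take multiples of the period.

\emph{Step 4: approximation by ellipsoids.} Fix $s\ge1$ and $K'>2(\kappa+1)s+8$. By \eqref{eq:all}, for large $n$ the Hamiltonian $H\circ\Theta_n$ satisfies the hypotheses of Proposition \ref{prop:step} with accuracy $K'$ and $L=L_n$. Let $b,\Theta$ be given by that proposition, and put $G=H-H_b\circ(\Theta_n\circ\Theta)^{-1}$. Then
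\[
\|G\|_0=O(L_n^{-K'}),\qquad \|G\|_{2s}=O(L_n^{2(\kappa+1)s}).
\]
By interpolation, $\|G\|_s\to0$ as $n\to\infty$. Since $s$ is arbitrary, Theorem \ref{thm:main} is proved. \qed

\subsection{Applications to the Kepler problem}

We first show that the criterion of \cite{HOQ26} for infinitely many periodic orbits becomes, near an ellipsoid, a criterion for invariant tori.

\begin{cor}\label{cor:crit}
Let $H$ be as in Theorem \ref{thm:main}, and let $\zeta$ be a periodic orbit. Suppose that $\zeta$ is hyperbolic, or that it bounds a disk-like global surface of section and violates \eqref{eq:chhl}. Then the flow has KAM tori.
\end{cor}

\begin{proof}
Case (iii) is excluded by the theorem of \cite{CHHL23} recalled in Section 1. In case (ii), let $T$ be the least common period. The monodromy of $\zeta$ has finite order, so $\zeta$ is not hyperbolic. All but finitely many orbits have minimal period $T$, and those different from $\zeta$ cross the section the same number $n$ of times. The section has area $A(\zeta)$, and $\vol$ is the integral of the return time over it. So $\vol=A(\zeta)T/n$. An orbit close to $\zeta$ follows it $T/A(\zeta)$ times, so its linking number with $\zeta$ is $n=\rho(\zeta)T/A(\zeta)$. Thus \eqref{eq:chhl} holds in case (ii) as well, and only (i) remains.
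\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kepler}]
(a) For $\beta=0$, every orbit on $\M(h,\varpi,0)$ comes from a Kepler ellipse of energy $h$. Its minimal period in the reduced space is the Kepler period. Indeed, if the ellipse is not a circle, this is the minimal period of the distance to the origin. If it is a circle, then it is inclined because $\fe>0$, and this is the minimal period of $z$. So the orbits form a smooth circle bundle, and by Stokes' theorem they all have the same action.

A contact form on $\mathbb S^3$ whose Reeb orbits are all periodic with the same minimal period is strictly contactomorphic to a multiple of the standard one \cite{ABHS18}. Extending along the Liouville flows, we get a symplectomorphism from a neighbourhood of $\M(h,\varpi,0)$ onto a neighbourhood of a round sphere in $\cc^2$. It maps the perturbed energy surface to a star-shaped hypersurface which is $C^N$-close to this sphere. Now apply Theorem \ref{thm:main}. Its three alternatives, with (ii) read as the periodicity of all orbits, are not affected by a change of time.

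(b) In suitable linear symplectic coordinates, the quadratic part at the minimum is some $H_a$. After a dilation, the energy surfaces converge in $C^\infty$ to $H_a^{-1}(1)$ as the energy decreases to the minimum. So Theorem \ref{thm:main} applies, locally uniformly in any parameters on which the Hamiltonian depends smoothly.

For the last statement we may take $\varpi=1$. Then $H_\varpi$ has a non-degenerate minimum at $(0,0,1,0)$, with frequencies $1$ and $\sqrt{1+\beta}$, and $\fe\to0$ is the limit in (b). Small changes of $\beta$ and $h$ near a point with $\beta=0$, $\fe>0$ are covered by (a). This defines $\mathcal U$.

By \cite{HOQ26}, $A(\zeta_k)^2/\vol=\sqrt{1+\beta}$. For $\fe\in(0,1)$, it is proved there that $\rho(\zeta_k)\ne\sqrt{1+\beta}$ if $\beta\in(-1,0)\setminus\{-3/4\}$, and that $\zeta_k$ is hyperbolic if $\beta=-3/4$. For $\beta>0$ we have $\rho(\zeta_k)>\sqrt{1+\beta}$ by \cite[Theorem 1.1]{HOQY26}. Corollary \ref{cor:crit} completes the proof.
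\end{proof}

\begin{rem}
The failure of \eqref{eq:chhl} is also known for the Euler orbit in the spatial isosceles three-body problem, for all mass ratios \cite{HLOQS26}, and for the planar orbit in the hip-hop $(1+2n)$-body problem \cite{HOQY26}. By the same argument, all sufficiently low energy surfaces of these problems have KAM tori, whatever the masses.
\end{rem}

\subsection{Applications to geodesic flows and disk maps}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
There is a double covering $\cc^2\setminus\{0\}\to T^*\mathbb S^2\setminus0$ which pulls the Liouville form back to $\lambda_0$ and the round norm to a multiple of $|w|^2$, see \cite{HP08}. The norm of $g$ pulls back to a function $H\in\cH$ to which Theorem \ref{thm:main} applies. The flow on $H^{-1}(1)$ is a double cover of the geodesic flow.

By the Lusternik--Schnirelmann theorem there are three simple closed geodesics, so case (iii) does not occur. In case (ii) all geodesics are closed, and $g$ is Zoll by \cite{GG81}. In case (i), the deck transformation maps each KAM torus either to a disjoint one or to itself, since these tori are minimal sets. In the latter case it acts as a translation. So the KAM tori project to KAM tori of the geodesic flow. The preimage of a projected torus consists of one or two disjoint tori in $\mathbb S^3$, and an embedded two-torus in $\rr P^3$ is two-sided and separating. Hence no orbit is dense.
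\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disk}]
Using a generating function, we write $f$ as the time-one map of a $C^N$-small Hamiltonian $G(t,x,y)$ which vanishes outside the unit disk and for $t$ near $0$ and $1$. Take a small disk in the round sphere which is transverse to the Hopf fibres and meets each of them at most once. After constant rescalings, there are symplectic flow-box coordinates $(t,E,x,y)$ near it in which the sphere is $\{E=0\}$. Replace this piece by $\{E+G=0\}$. The new hypersurface is $C^N$-close to the sphere, and its return map to the disk is $f$.

The Hopf fibres which miss the disk are still periodic, so case (iii) does not occur. In case (ii), $f$ has finite order and is the identity on an open set, so $f=\id$. Hence (i) holds. Each KAM torus meets the disk transversally, in finitely many circles which are permuted by $f$. These are the required circles.
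\end{proof}

\appendix

\section{Smoothing, interpolation and moderate objects}\label{app:calc}

We recall the standard estimates used above, see \cite[Appendix A]{Ho76}. On a compact manifold, here $\mathbb S^3$, there are smoothing operators $S_L$ such that, for $0\le s\le s'$,
\[
\|S_Lf\|_{s'}\le C_{s'}L^{s'-s}\|f\|_s,\qquad \|f-S_Lf\|_s\le C_{s'}L^{s-s'}\|f\|_{s'} .
\]
We also have the interpolation inequality $\|f\|_s\le C_{s'}\|f\|_0^{1-s/s'}\|f\|_{s'}^{s/s'}$. These estimates extend to homogeneous functions.

By the Leibniz and Fa\`a di Bruno formulas, sums, products, derivatives and compositions of moderate objects are moderate. So are the reciprocal and the square root of a moderate function bounded below by $L^{-C}$, and the inverse of a moderate diffeomorphism with Jacobian at least $L^{-C}$. The inverse function theorem holds on balls of radius $L^{-C}$. Each operation changes the absolute exponent, and we apply only an absolutely bounded number of them in succession. We need three further facts.

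\begin{enumerate}
\item[(a)] \emph{Even functions.} If $f$ is even and $f(x)=\tilde f(x^2)$, then $\tilde f^{(s)}$ is bounded by a constant times $\sup|f^{(2s)}|$. So $\tilde f$ is moderate if $f$ is.

\item[(b)] \emph{The Morse lemma.} Let $g$ be moderate, with a critical point at $0$ and $|\det D^2g(0)|\ge L^{-C}$. Write $g(x)-g(0)=\langle Q(x)x,x\rangle$ with $Q(x)=\int_0^1(1-t)D^2g(tx)\,dt$. On a ball of radius $L^{-C}$, the matrix $Q(0)^{-1}Q(x)$ is close to the identity. The map $x\mapsto(Q(0)^{-1}Q(x))^{1/2}x$ is a moderate chart with moderate inverse, in which $g-g(0)$ is the quadratic form $Q(0)$. It commutes with the linear symmetries of $g$. A linear change of variables, with norm and inverse at most $L^C$, gives the normal form.

\item[(c)] \emph{Flows.} Let $X$ be a moderate vector field. Suppose that $\|D\varphi^t\|\le L^C$ for $|t|\le2\pi$ on an invariant set. Then $\varphi^t$ is moderate there, jointly in $t$ and in the point. Indeed, for $s\ge2$, the derivative $D^s\varphi^t$ solves the variational equation with a source term. This term is a sum of expressions $D^jX(D^{s_1}\varphi^t,\dots,D^{s_j}\varphi^t)$ with $j\ge2$, $s_i\geq1$ and $\sum s_i=s$. Variation of constants and induction give $\|D^s\varphi^t\|\le C_sL^{C_1(2s-1)}$, with $C_1$ a large absolute constant.
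\end{enumerate}

\section{The twist theorem}

We use KAM theory only in the following classical form. It is due to Moser \cite{M62}, and the statement on the measure is due to Lazutkin \cite{La93} and P\"oschel \cite{P82}. Here $\TT=\rr/2\pi\mathbb Z$.

\begin{thm}\label{thm:kam}
There are an integer $s_0$ and $\delta_0>0$ with the following property. Let $f:\TT\times[-1,1]\to\TT\times\rr$ be a $C^\infty$ exact area-preserving embedding which is $\delta_0$-close in $C^{s_0}$ to
\[
(\theta,\eta)\longmapsto(\theta+\omega+\eta,\eta)
\]
for some $\omega\in\TT$. Then a set of positive area is filled with $f$-invariant $C^\infty$ graphs over $\TT$. On each of them $f$ is smoothly conjugate to a Diophantine rotation, and different graphs have different rotation numbers.
\end{thm}

The constant $\delta_0$ can be chosen independently of $\omega$, because $\TT$ is compact.

\end{document}
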